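\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\XX}{{\mathbb X}}
\newcommand{\YY}{{\mathbb Y}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cG{{\mathcal G}}
\newcommand\cI{{\mathcal I}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cS{{\mathcal S}}
\newcommand\D{\partial}
\newcommand\vp{\varphi}
\newcommand\eps{\varepsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\mez}{\frac12}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{Collapse of Weak Laser Beams in Zakharov Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
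\maketitle

\begin{abstract}
We consider the paraxial Zakharov system for a laser beam of finite power which enters a plasma at rest. We prove that smooth, rapidly decreasing beams of arbitrarily small power and intensity can become singular at a finite distance. Thus the model has no critical power for collapse. The singularity results from an infinite succession of acoustic amplifications. We also show that the boundary value problem is well posed in $H^s(\RR^2)$ for $s>1/2$, whereas for $s<1/2$ the beams which collapse before any given distance are dense.
\end{abstract}

\tableofcontents

\section{Introduction}

In the paraxial approximation, the envelope $E$ of a laser beam and the variation $n$ of the density of a plasma satisfy the dimensionless system
\begin{equation}\label{cauchy}
\left\{\begin{aligned}
& i(\D_t+\D_z)E+\Delta E=nE,\\
& (\D_t^2-\Delta)n=\Delta|E|^2 .
\end{aligned}\right.
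\end{equation}
The beam travels along the $z$ axis, and $\Delta$ is the Laplacian in the transverse variable $x\in\RR^2$. For decaying data, local solutions of the Cauchy problem were constructed by Linares, Ponce and Saut \cite{LPS}. The regularity was lowered in \cite{BL,Ka}, and then by Herr, Kato, Kinoshita and Spitz \cite{HKKS} to $s>\mez$ transverse derivatives. For periodic data the problem is ill-posed \cite{CM}.

A beam which is sent through the plane $z=0$ into a plasma at rest is described, in the retarded time $t-z$ which we call $t$ again, by the Goursat problem
\begin{equation}\label{sys}
\left\{\begin{aligned}
& i\D_zE+\Delta E=nE,\\
& (\D_t^2-\Delta)n=\Delta|E|^2 ,
\end{aligned}\right.
\end{equation}
\begin{equation}\label{data}
n_{|t=0}=\D_tn_{|t=0}=0,\qquad E_{|z=0}=E_0 .
\end{equation}
M\'etivier \cite{Me} proved that a constant field $\underline E$ amplifies acoustic oscillations of frequency $k$ at the rate
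\begin{equation}\label{rate}
\exp\sqrt{2k|\underline E|^2zt},
\end{equation}
and that \eqref{sys} \eqref{data} is ill-posed in periodic Sobolev spaces. This led him to question the adequacy of the model. One may hope that the trouble comes from periodicity, and that it disappears for localized beams, at least when they are weak.

The natural measure of strength is the \emph{power} $\int|E(t,z,x)|^2dx$. It is independent of $z$, and it is invariant under the scaling of \eqref{sys}. For the two classical reductions of \eqref{cauchy} there is a \emph{critical power} below which no singularity forms. These are the stationary equation $i\D_zE+\Delta E=-|E|^2E$ (see \cite{We}) and the two dimensional Zakharov system, which governs the solutions independent of $z$ (see \cite{AA}). The collapsing solutions of Glangetas and Merle \cite{GM} lie above this threshold and start from a plasma which is not at rest. The recent blow-up theorems \cite{Yi,Li} concern the fully dispersive system. We know of no earlier construction of a singularity from smooth data for \eqref{sys} \eqref{data} on $\RR^2$, nor for \eqref{cauchy} with small power.

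Our main result is that \emph{the full model has no critical power}.

\begin{theo}\label{main}
Let $T>0$, $0\le s<\mez$, $\delta>0$ and $\Psi\in C^\infty_0(]0,T]\times\RR^2)$. There are $Z\in\,]0,\delta]$ and a solution $(E,n)\in C^\infty([0,T]\times[0,Z[\,;\cS(\RR^2))$ of \eqref{sys} \eqref{data}, vanishing for $t$ near $0$, such that
\begin{equation}\label{small}
\sup_{0\le t\le T}\|E_0(t)-\Psi(t)\|_{H^s\cap L^\infty}\le\delta,
\end{equation}
and such that, for a sequence $z_j\to Z$ and a convergent sequence $x^{(j)}$ in $\RR^2$,
\begin{equation}\label{blow}
|E(T,z_j,x^{(j)})|\to\infty,\qquad
\|E(T,z_j)\|_{H^\sigma}\to\infty\quad\text{for all }\sigma>0 .
\end{equation}
\end{theo}

Here $\cS$ is the Schwartz space. With $\Psi=0$, the theorem gives beams of prescribed duration, whose power and incoming intensity are as small as we wish, and whose intensity becomes infinite inside the plasma. The restriction on $s$ is sharp, up to the endpoint.

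\begin{theo}\label{wp}
Let $s>\mez$ and $T>0$. Every element of $C^0([0,T];H^s)$ has a neighborhood $\mathcal V$ for which there is $Z>0$ with the following property. For $E_0\in\mathcal V$, the problem \eqref{sys} \eqref{data} has a solution $E\in C^0([0,T]\times[0,Z];H^s)$, which is a Lipschitz function of $E_0$. It is unique in the class $C^0([0,T];\XX^s)$ of Section~4. There is $c_s>0$ such that one can take $Z=1$ when $T\sup_t\|E_0(t)\|^2_{H^s}\le c_s$.
\end{theo}

Theorem~\ref{wp} is an adaptation of the method of \cite{HKKS} to the Goursat problem. It is proved in Section~5, together with the following consequence of Theorem~\ref{main}.

\begin{cor}\label{cor}
For all $\delta>0$ there are Cauchy data $(E,n,\D_tn)_{|t=0}$ in $H^\infty(\RR^3)$, with $\sup_z\|E(0,z)\|_{L^2(\RR^2)}\le\delta$, for which \eqref{cauchy} has no solution in $C^\infty([0,\infty[\,;H^\infty(\RR^3))$.
\end{cor}

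The mechanism is as follows. A wave of frequency $(k,0)$ moves in $x_1$ with speed $2k$. When it crosses a localized beam, the quantity $2k|\underline E|^2z$ in \eqref{rate} is replaced by the \emph{line density}
\[
\Lambda=\int|E(t,z,x_1,0)|^2\,dx_1 .
\]
The amplification is now bounded in $k$, and it is controlled by the $H^s$ norm when $s>\mez$. But $\Lambda$ is not controlled by the power, and it increases when a beam is focused. We therefore send across a first beam, the \emph{pump}, a very weak \emph{converging} wave of very high frequency. This wave is amplified, leaves the pump, and approaches its focus. There it has line density about $\Lambda^{3/2}$, and it serves as a pump for the next wave. The gain is so large that the sum of all the incoming waves is smooth, and the successive steps take place within a finite distance. One step is described approximately in Section~2. In Section~3 we make it exact and iterate it. The auxiliary estimates are proved in Section~4.

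The amplification is known in physics as stimulated Brillouin scattering (see \cite{Kr}, and \cite{LR} for the forward scattering which occurs here). We describe it by weakly nonlinear geometric optics (see \cite{JMR}). The idea of producing a singularity from infinitely many layers, each amplified by the previous ones, comes from the work of C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng in fluid mechanics \cite{CMZZ,CMZ}. Sequences of exact solutions, obtained by an expansion and a correction and having summable increments of the data, are used for the Euler equations in \cite{OA}; see also \cite{ABC}. What is specific to our construction is the combination of acoustic amplification with focusing.

\section{Amplification of a converging wave}

\subsection{Notations and statement}

Let $\Box=\D_t^2-\Delta$, let $\Box^{-1}$ be its inverse with zero data at $t=0$, and let $\cN=\Box^{-1}\Delta$. The system becomes
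\[
\cP(E):=i\D_zE+\Delta E-E\,\cN|E|^2=0 .
\]
In the construction we take $T=1$. The functions are defined for $t\le1$, are smooth in $(t,x)$, and vanish for $t\le t_1$, where $t_1\in\,]0,1[$ is fixed. We choose a function $\chi$ of Gevrey class $2$, with $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\mez,\mez]$. The letters $C$ and $c$ denote positive constants which depend only on $\chi$.

If $V$ is a normed space of functions of $(z,x)$ or of $x$, we set
\[
\|u\|_{V,h}=\sup_t\sum_{p\ge0}\frac{h^p}{p!^2}\max_{|\alpha|=p}\|\D^\alpha_{t,x}u(t)\|_V .
\]
We write $\|u\|_h$ when $V=L^\infty_zL^2_x$, and we say that $u$ has \emph{size} $K$ if $\|u\|_{1/K}\le K$.

All the parameters are functions of one large number $\Lambda$:
\begin{equation}\label{param}
\begin{gathered}
\Gamma=\Lambda^{1/100},\quad \mu=\frac1\Gamma,\quad \gamma=\frac{\Lambda}{4\Gamma},\quad
\tau=\frac{\Gamma^2}{\gamma},\quad A=\Lambda^{3/4},\\
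K=\exp\Gamma^{1/2},\qquad M=\lceil\exp\Gamma^{3/5}\rceil,\qquad k=\exp\Gamma^{2/3}.
\end{gathered}
\end{equation}
The new wave will have frequency $k$, angular aperture $1/M$ and duration $\tau$, and it will gain the factor $e^\Gamma$. We constantly use that, for any fixed $C$ and large $\Lambda$,
\begin{equation}\label{hier}
\Lambda^C\le K,\qquad K^C\le M,\qquad M^C\le k,\qquad k^C\le e^\Gamma .
\end{equation}

\begin{defi}\label{pump}
Let $10\le R\le\Gamma$, $0\le\ell\le R$ and $t_1\le1-\tau$. A function $\Phi(t,x)$ is a pump with parameters $(\Lambda,R,\ell)$ if

i) it has size $K$, and is supported in $S_0=\{|x|\le R,\ x_1\le\ell\}$ for all $t$;

ii) the function $F(y)=\Phi(1,y,0)$ satisfies $\int|F|^2dy=\Lambda$;

iii) the function
\[
\Theta(y)=\tau\sup_{1-\tau\le t\le1}\big|(\D_t\Phi-\D_{x_1}\Phi)(t,y+1-t,0)\big|
\]
satisfies $\int\Theta^2dy\le\Gamma^{-20}\Lambda$.
\end{defi}

The last condition means that, on the axis and for $t\ge1-\tau$, the pump is nearly a traveling wave moving at the speed of sound.

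\begin{prop}\label{wkb}
Let $\Phi$ be a pump with parameters $(\Lambda,R,\ell)$, with $\Lambda$ large enough. Let $\zeta_1=2R-2\tau$ and $\ell'=\ell+1/R$. There is a smooth function $E^a$, defined for $0\le z\le\zeta_1/k$ and supported in $|x|\le6R$, with the following properties.

i) $E^a_{|z=0}=\Phi+e^{ik(x_1+t)}w$, where $w$ is supported in $x_1\le-R-15$ and $\|w\|_{cM/k}\le e^{-\Gamma/2}$.

ii) For $h=k^{-2}$ we have $\|\cP(E^a)\|_h\le e^{-\sqrt M}$ and
\[
\|E^a\|_{L^\infty,h}+k^{-1}\|\nabla E^a\|_{L^\infty,h}+k^{-1}\big\|\cN|E^a|^2\big\|_{L^\infty,h}\le K^C .
\]

iii) $\Phi'=E^a_{|z=\zeta_1/k}$ is a pump with parameters $(\Lambda',6R,\ell')$, where $\frac16\Lambda^{3/2}\le\Lambda'\le\Lambda^{3/2}$. Moreover
\begin{equation}\label{lower}
|\Phi'(1,\ell'-4\tau,0)|\ge A,\qquad
\|\Phi'(1)\|_{H^\sigma}\ge k^\sigma M^{-C}\quad(0\le\sigma\le1).
\end{equation}
\end{prop}

The proof occupies the rest of this section.

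\subsection{The profile equations}

We use polar coordinates centered at the focus $(\ell',0)$:
\[
x=(\ell',0)+r\omega,\qquad\omega=(-\cos\vartheta,\sin\vartheta).
\]
Let $\zeta=kz$ and $\vp=t-\zeta-r$. We look for
\[
E=\sum_mE_m(t,\zeta,x)e^{im\theta},\qquad
n=k\nu=k\sum_m\nu_m(t,\zeta,x)e^{im\theta},\qquad\theta=k\vp,
\]
with $\nu$ real. Put $\rho=|E|^2$ and $D=r^{-1/2}\D_r\,r^{1/2}$. Identifying the harmonics in \eqref{sys}, we get
\begin{equation}\label{prof}
\begin{aligned}
& i(\D_\zeta-2mD)E_m+km(1-m)E_m+k^{-1}\Delta E_m=(\nu E)_m,\\
& (\D_t+D)\nu_m=\frac{im}2\rho_m-\frac1kD\rho_m+\frac{k^{-1}\Delta\rho_m-\Box\nu_m}{2imk}\qquad(m\ne0),
\end{aligned}
\end{equation}
and $\nu_0=k^{-1}\cN\rho_0$. We take this last relation as the definition of $\nu_0$, and we write
\begin{equation}\label{ansatz}
\begin{aligned}
E&=\Phi+v+r^{-1/2}ae^{i\theta}+k^{-2/3}\tilde E,\\
\nu&=\nu_0+r^{-1/2}\big(be^{i\theta}+\bar be^{-i\theta}+k^{-1/3}\tilde\nu\big).
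\end{aligned}
\end{equation}
Here $v,a,b$ are independent of $\theta$, $\tilde E$ has only harmonics $m\ne0,1$, and $\tilde\nu$ is real and has only harmonics $|m|\ge2$. With
\[
X=\D_\zeta-2\D_r,\qquad Y=\D_t+\D_r,
\]
the equations for $U=(v,a,b,\tilde E,\tilde\nu)$ take the form
\begin{equation}\label{three}
\left\{\begin{aligned}
\D_\zeta v&=-ir^{-1}a\bar b+k^{-1/3}G_1,\\
Xa&=-i(\Phi+v)b+k^{-1/3}G_2,\\
Yb&=\tfrac i2(\overline\Phi+\bar v)a+k^{-1/3}G_3,\\
\tilde E&=k^{-1/3}G_4,\qquad Y\tilde\nu=k^{-1/3}G_5 .
\end{aligned}\right.
\end{equation}
For $\tilde E$ we have divided by $km(1-m)$. For $\tilde\nu$ we have used that every term of $\rho_m$, $|m|\ge2$, contains a factor $k^{-2/3}\tilde E$ or its conjugate.

We need two facts about the $G_i$, which are read from \eqref{prof} and \eqref{ansatz}.
\begin{itemize}
\item[(G1)] They are finite sums of terms of degree at most three in $\Phi$, $U$ and their conjugates. Each term involves at most two derivatives in $(t,\zeta,x,\theta)$. The other operations are the multiplications by $\omega$, by powers of $r^{\pm1/2}$ and by nonpositive powers of $k$, the operator $\Box^{-1}$ in $\nu_0$, and Fourier multipliers in $\theta$. These multipliers are composed of the selection or removal of one mode and of the symbols $1/m$ and $1/(1-m)$. They are bounded on $L^\infty_\theta$, the last two because their kernels are in $L^2$.
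\item[(G2)] Each term of $G_2,\dots,G_5$ is a nonzero harmonic. Hence it contains a factor $a$, $b$, $\tilde E$ or $\tilde\nu$, possibly conjugated or differentiated, to which $\Box^{-1}$ is not applied.
\end{itemize}

Let $\varrho=4R-2\zeta$ and $q=r-\varrho-(t-1)$, so that $Xq=Yq=0$. The oscillations are located in
\[
\Sigma=\{1-\tau\le t\le1,\ \ 0\le\zeta\le\zeta_1,\ \ |q|\le\tau,\ \ |\vartheta|\le1/M\},
\]
where $2\tau\le\varrho/2\le r\le5R$. In the coordinates $(t,\zeta,q,\vartheta)$ we have $X=\D_\zeta$ and $Y=\D_t$. We denote by $X^{-1}$ the integration along $X$ from $\zeta=0$, and by $Y^{-1}$ the integration along $Y$ from $t=1-\tau$. The incoming wave is
\[
a^{in}=Ae^{-\Gamma+\gamma(t-1)}\,\chi\Big(\frac{t-1}\tau\Big)\chi\Big(\frac q\tau\Big)\chi(M\vartheta),
\qquad Xa^{in}=0 .
\]
We integrate \eqref{three} with $v=0$ and $a=a^{in}$ at $\zeta=0$, and obtain
\begin{equation}\label{fix}
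U=U^{in}+\cL U+\cQ(U)+\cG(U).
\end{equation}
Here $U^{in}=(0,a^{in},0,0,0)$,
\begin{align*}
\cL U&=\big(0,\ -iX^{-1}(\Phi b),\ \tfrac i2Y^{-1}(\overline\Phi a),\ 0,\ 0\big),\\
\cQ(U)&=\Big(-i\int_0^\zeta r^{-1}a\bar b\,d\zeta',\ -iX^{-1}(vb),\ \tfrac i2Y^{-1}(\bar va),\ 0,\ 0\Big),
\end{align*}
and $\cG$ collects the contributions of the $k^{-1/3}G_i$.

Let $\Sigma_1=\Sigma\cap\{r\ge1/R,\ \zeta\ge1\}$ and $S_1=\{1/R\le r\le4R+\tau,\ |\vartheta|\le1/M\}$. We impose
\begin{equation}\label{supp}
\begin{gathered}
{\rm supp}\,a\subset\Sigma,\qquad{\rm supp}\,(b,\tilde E,\tilde\nu)\subset\Sigma_1,\\
{\rm supp}\,v\subset\{x\in S_0\}\cup\{x\in S_1,\ \zeta\ge1\}.
\end{gathered}
\end{equation}
These conditions are preserved by the right hand side of \eqref{fix}. Indeed $S_0\subset\{r\ge1/R\}$, and $\Sigma$ does not meet $\{x\in S_0\}$ when $\zeta\le1$. Thus outside $\Sigma_1$ we have $\nu=\nu_0$, and locally $E$ has a single harmonic, $m=0$ or $m=1$. So the sources of $b,\tilde E,\tilde\nu$ are supported in $\Sigma_1$, and the source of $v$ is supported in $\Sigma_1\cup{\rm supp}(\Phi+v)$. Finally $Y^{-1}$ preserves the property of being supported in $\Sigma_1$, because $Yr=1$.

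\subsection{Estimates}

The operator $\cG$ loses derivatives, so we only perform $M$ iterations of \eqref{fix}, in a decreasing scale of Gevrey norms. Let $\D=(\D_t,\frac1{20}\D_\zeta,\D_x,\D_\theta)$. For $0\le j\le2M$ we define the following functions of $(t,\zeta,x)$:
\[
|u|_p=\max_{|\alpha|=p}\sup_\theta|\D^\alpha u|,\qquad
[u]_j=\sum_p\frac{h_j^p}{p!^2}|u|_p,\qquad
\{u\}_j=[u]_j+\gamma^{-1}[Yu]_j,
\]
\[
h_j(t,\zeta)=\Big(1-\frac j{4M}\Big)M^{-2}\Big(\frac{\varrho}{4R}\Big)^{C_1}e^{-C_1(t-1+\tau)_+/\tau}.
\]
The constant $C_1$ is fixed by the next lemma, and $M^{-3}\le h_j\le M^{-2}$. We use $\{u\}_j$ only where $r\ge2\tau$, and we often omit the index $j$.

\begin{lem}\label{maj}
For a suitable $C_1$ the following estimates hold.

i) $[uv]\le[u][v]$, $\{uv\}\le\{u\}\{v\}$, $[\Box^{-1}f]\le\sup[f]$, and $[\D^\alpha u]_{j+1}\le M^C[u]_j$ for $|\alpha|\le3$.

ii) $\{\int_0^\zeta f\,d\zeta'\}\le\int_0^\zeta\{f\}\,d\zeta'+M^{-2}\{f\}$.

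iii) If $f$ is supported in $\Sigma$, then $\{Y^{-1}f\}\le Y^{-1}\{f\}$ and $\{X^{-1}f\}\le X^{-1}\{f\}+\{f\}^0$. Here $\{f\}^0$ is the value of $\{f\}$ at the point where the integral curve of $X$ meets $\zeta=0$.
\end{lem}

The proof is in Section~4. We now introduce weights which follow the amplification within a bounded factor. Let $y=\ell'-r+t-1$. Then $Xy=2$ and $Yy=0$. On the axis $\vartheta=0$ we have $y=x_1+t-1$ and $Y=\D_t-\D_{x_1}$. Set
\[
g(y)=|F(y)|+\Gamma^5\Theta(y)+1 .
\]
By Definition~\ref{pump}, $1\le g\le K^C$ and $\int_{-7R}^{2R}g^2\,dy\le\Lambda(1+C\mu^5)$. Moreover
\begin{equation}\label{axis}
|\Phi-F(y)|\le\mu^5g,\quad\tau|Y\Phi|\le\mu^5g\qquad\text{for }\vartheta=0,\ \ t\ge1-\tau .
\end{equation}
The points of $\Sigma$ are within $5R/M$ of the axis. Since $\Phi$ has size $K$ and $h_j\le M^{-2}$, it follows that
\begin{equation}\label{phig}
\{\Phi\}\le|F|+2\Theta+K^C/M\le g\qquad\text{on }\Sigma .
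\end{equation}
With $\gamma_1=(1-\mu)\gamma$, define on $\Sigma$
\[
W=Ae^{-\Gamma}\exp\Big(\gamma_1(t-1)+\frac{(1+\mu)^2}{4\gamma_1}\int_{-7R}^yg^2\Big),
\qquad W_1=\frac{(1+\mu)g}{2\gamma_1}\,W .
\]
On $\Sigma$ we have $-7R\le y\le2R$. Because $\Lambda/4\gamma=\Gamma$ and $\mu\Gamma=1$,
\begin{equation}\label{weight}
W\le CA,\qquad XW=(1+\mu)\,gW_1,\qquad YW_1=(1+\mu)\,\tfrac12gW .
\end{equation}
For $U$ satisfying \eqref{supp}, let $\|U\|_{(j)}$ be the least number $N$ such that
\[
\{v\}_j\le N\mu^{10}g,\qquad\{b\}_j\le NW_1,\qquad
\{a\}_j,\ \{\tilde E\}_j,\ \{\tilde\nu\}_j\le NW .
\]
These norms decrease with $j$.

\begin{lem}\label{iter}
Define $U^0=0$ and $U^{j+1}=U^{in}+\cL U^j+\cQ(U^j)+\cG(U^j)$. For $0\le j\le M$,
\[
\|U^j\|_{(j)}\le8\Gamma,\qquad\|U^{j+1}-U^j\|_{(j+1)}\le4(1-\mu/2)^j .
\]
\end{lem}

\begin{proof}
{\bf a)} We have $|a^{in}|\le W$ and $\gamma^{-1}|Ya^{in}|\le(1+C\mu^2)W$. The terms with $p\ge1$ in $\{a^{in}\}$ add up to at most $CMh_jW$. Hence $\|U^{in}\|_{(0)}\le3$.

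{\bf b)} The function $b$ vanishes near $\zeta=0$. Therefore Lemma~\ref{maj}, \eqref{phig} and \eqref{weight} give
\begin{equation}\label{L}
\|\cL U\|_{(j)}\le(1+\mu)^{-1}\|U\|_{(j)} .
\end{equation}

{\bf c)} In the same way, the second and third components of $\cQ$ come from bilinear maps of norm at most $\mu^{10}$. In the first component, $\{r^{-1}\}\le CR$ on the support of $b$, and for fixed $(t,x)$ the integrand is supported in an interval of length $\tau$. For arguments of norm one, this component is thus bounded by
\[
CR(\tau+M^{-2})\gamma^{-1}A^2g\le C\mu^{45}g .
\]
So $\cQ$ comes from a bilinear map of norm at most $\mu^{10}$. Its Lipschitz constant on the ball of radius $8\Gamma$ is at most $16\mu^9$.

{\bf d)} Let $U$ and $U'$ be in this ball for the norm $\|\cdot\|_{(j)}$. The majorants of their components, of $\Phi$, and of the coefficients in (G1) are at most $K^C$. By Lemma~\ref{maj} i), (G1) and (G2),
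\begin{align*}
\{G_1(U)-G_1(U')\}_{j+1}&\le M^C\|U-U'\|_{(j)},\\
\{G_i(U)-G_i(U')\}_{j+1}&\le M^CW\|U-U'\|_{(j)}\qquad(i\ge2).
\end{align*}
Also $\{G_1(0)\}\le M^C$, and $G_i(0)=0$ for $i\ge2$. The weight $W$ is nondecreasing along $X$ and $Y$, and $W\le2\gamma W_1$. By Lemma~\ref{maj} ii), iii) and \eqref{hier}, we obtain $\|\cG(0)\|_{(1)}\le k^{-1/4}$ and
\[
\|\cG(U)-\cG(U')\|_{(j+1)}\le k^{-1/4}\|U-U'\|_{(j)} .
\]
Since $(1+\mu)^{-1}+16\mu^9+k^{-1/4}\le1-\mu/2$, the lemma follows by induction.
\end{proof}

From now on $U=U^M$, and $E^a$ is given by \eqref{ansatz} with $\zeta=kz$ and $\theta=k\vp$. By \eqref{supp}, $E^a$ is supported in $\{|x|\le6R,\ x_1\le\ell'\}$. The error in \eqref{fix} satisfies
\begin{equation}\label{err}
\|U^{M+1}-U^M\|_{(M+1)}\le4e^{-M/2\Gamma}\le e^{-2\sqrt M}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{wkb}, i) and ii)]
At $\zeta=0$ we have $v=0$, $\tilde E=0$ and $a=a^{in}$. Hence $w=r^{-1/2}a^{in}e^{-ik(r+x_1)}$, and $x_1\le-3R+2$ on its support. On the complex neighborhood of radius $M/k$ of this support, $|\nabla(r+x_1)|\le C/M$. By Cauchy's inequalities, the derivatives of order $p$ of $e^{-ik(r+x_1)}$ are bounded on the support by $C(Ck/M)^pp!$. Those of $r^{-1/2}a^{in}$ are bounded by $CAe^{-\Gamma}(CM)^pp!^2$. This proves i).

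If a profile $u$ is independent of $\theta$, or is supported in $r\ge2\tau$, the formula of Fa\`a di Bruno gives
\[
\big|\D^\alpha_{t,x}\big(u(t,\zeta,x,k\vp)\big)\big|\le(kM^C)^{|\alpha|}|\alpha|!^2\sup\,[u]_j .
\]
So the norm $\|\cdot\|_{L^\infty,h}$ of the composed function is at most $2\sup[u]_j$. This gives the bound for $E^a$. It also gives the bounds $kK^C$ for $\nabla E^a$ and $k\nu$, because the majorants of $\D_\theta E$ and $\nu-\nu_0$ are at most $K^C$, and those of $\nabla_xE$ and $\cN\rho_0$ are at most $M^C$.

By \eqref{err}, the pair $(E^a,k\nu)$ solves the two equations \eqref{sys} up to errors $f_1,f_2$, supported in $|x|\le6R$, with $\|f_i\|_{L^\infty,h}\le k^Ce^{-2\sqrt M}$. Then
\[
k\nu-\cN|E^a|^2=\Box^{-1}f_2,\qquad\cP(E^a)=f_1+E^a\,\Box^{-1}f_2 .
\]
Since $\Box^{-1}$ is bounded on $L^\infty$ and commutes with $\D_{t,x}$, this proves ii).
\end{proof}

\subsection{The amplified wave}

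\begin{proof}[Proof of Proposition~\ref{wkb}, iii)]
{\bf a)} On the axis $\vartheta=0$ we compare $(a,b)$ with
\[
a^*=a^{in}\exp\Big(\frac1{4\gamma}\int_{-\infty}^y|F|^2\Big),\qquad
b^*=\frac{i}{2\gamma}\overline F a^* .
\]
We have $|a^*|\le W$, $|b^*|\le W_1$, and $a^*=a^{in}$ at $\zeta=0$. Moreover
\[
Xa^*=-iFb^*,\qquad\big|Yb^*-\tfrac i2\overline Fa^*\big|\le Ce^{-\Gamma/2}gW .
\]
Indeed the last error comes from the cut-off in time. It is supported in $t\le1-\tau/2$, where $e^{(\gamma-\gamma_1)(t-1)}\le e^{-\Gamma/2}$.

Use the norm $\sup_{\vartheta=0}\max(|a|/W,|b|/W_1)$, for which \eqref{L} also holds. By \eqref{axis}, $(a^*,b^*)$ solves the linear equation $U=U^{in}+\cL U$ up to an error of norm at most $C\mu^5$. So does $(a,b)$, by \eqref{err} and the estimates of $\cQ$ and $\cG$. Since $({\rm Id}-\cL)^{-1}$ has norm at most $2\Gamma$, we get $|a-a^*|\le C\mu^4A$.

At $\zeta=\zeta_1$, the set $\Sigma$ lies in $r\le5\tau<1/R$. By \eqref{supp}, $\tilde E$ vanishes there, and
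\begin{equation}\label{new}
\Phi'=(\Phi+v)+\psi,\qquad\psi=r^{-1/2}ae^{ik\vp},
\end{equation}
where the two terms have disjoint supports. On the support of $\psi$, at $t=1$, we have $y>\ell$, so that the exponential in $a^*$ equals $e^\Gamma$. Therefore
\begin{equation}\label{out}
a=A\big(\chi(q/\tau)+O(\mu^4)\big),\quad r=4\tau+q,\qquad\text{for }t=1,\ \zeta=\zeta_1,\ \vartheta=0 .
\end{equation}

{\bf b)} As $|v|\le8\mu^9g$, the line density of $\Phi+v$ is at most $C\Lambda$. The integral of $\chi(q/\tau)^2/(4\tau+q)$ lies in $[\frac29,\frac23]$. Thus \eqref{out} gives $A^2/6\le\Lambda'\le A^2$.

Let $\Gamma',\tau',K'$ be associated with $\Lambda'$ by \eqref{param}. Then $\mez\Gamma^{3/2}\le\Gamma'\le\Gamma^{3/2}$, and consequently
\begin{equation}\label{next}
6R\le\Gamma',\qquad k^4\le K'\le\exp\Gamma^{3/4},\qquad\gamma\tau'\le\Gamma^{-46}.
\end{equation}
In particular $\tau'\le\tau$, and $\Phi'$ has size $K'$ by ii).

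It remains to check condition iii) of Definition~\ref{pump}. On the axis, for $t\ge1-\tau$, we have $|Y(\Phi+v)|\le C\gamma g(y)$, with support in $-7R\le y\le2R$. Since $Y\vp=0$, we also have $|Y\psi|\le C\gamma\Gamma A\tau^{-1/2}$, with $y$ in a fixed interval of length $2\tau$. Hence the function $\Theta'$ associated with $\Phi'$ satisfies
\[
\int\Theta'^2dy\le C(\gamma\tau')^2\Gamma^2A^2\le C\Gamma^{-90}\Lambda'\le\Gamma'^{-20}\Lambda' .
\]

{\bf c)} The first estimate \eqref{lower} follows from \eqref{out}. Since $|\nabla a|\le M^C$, \eqref{out} also gives $\|\psi(1)\|_{L^2}\ge M^{-C}$. Writing $e^{ik\vp}=ik^{-1}\omega\cdot\nabla e^{ik\vp}$, we find $\|\psi(1)\|_{H^{-1}}\le M^Ck^{-1}$, and by interpolation $\|\psi(1)\|_{H^{-\sigma}}\le M^Ck^{-\sigma}$. By \eqref{new}, $\int\Phi'\overline\psi\,dx=\|\psi\|_{L^2}^2$. The second estimate \eqref{lower} follows.
\end{proof}

\section{The collapse}

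\subsection{The method of proof}

Suppose that an exact solution is known for $0\le z\le z_0$, and that its trace at $z_0$ is a pump. Proposition~\ref{wkb} provides a new pump a little further. We take it as data and solve the equation \emph{backwards} in $z$, still forwards in $t$. In this way the new pump keeps its compact support, and the new boundary value is found at the end. Two tools are needed. They are proved in Section~4.

\begin{lem}\label{tail}
Let $u$ have size $K_1\ge2$ on an interval of $z$ of length at most $1$.

i) If $\|u(t,z)\|_{L^2}\le\eps$ for all $(t,z)$, then $\|u\|_{c/K_1}\le CK_1\eps^{1/4}$.

ii) Suppose that $\cP(u)=0$ and that $u_{|z=z_0}$ is supported in $x_1\le0$. Then for all $V>0$
\[
\int_{x_1\ge1+V|z-z_0|}|u(t,z,x)|^2dx\le CK_1^3\,e^{-c\sqrt{V/K_1}} .
\]
The corresponding estimate holds for any other half plane.
\end{lem}

For $i=1,2$, let $L_i^{p,q}$ be the space $L^p$ in $x_i$ with values in $L^q$ of the variables $(z,x_{3-i})$, and let $\cB=L_1^{2,\infty}\cap L_2^{2,\infty}$.

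\begin{prop}\label{stab}
Let $J$ be a compact interval of length $|J|\le1$ and let $z_*$ be one of its endpoints. Let $0<h\le\mez$ and $B\ge1$. Suppose that, for $z\in J$,
\begin{equation}\label{hypB}
\|E^a\|_{\cB\cap L^\infty,h}+|J|\,\|\nabla E^a\|_{L^\infty,h}+|J|\,\big\|\cN|E^a|^2\big\|_{L^\infty,h}\le B,
\end{equation}
\[
\eps:=\|\cP(E^a)\|_h+\|e_0\|_h\le h^Ce^{-CB^3}.
\]
Then there is $e$ such that $\cP(E^a+e)=0$ on $J$, $e_{|z=z_*}=e_0$, and $\|e\|_{h/2}\le e^{CB^3}\eps$.
\end{prop}

The point is that $h$ enters only through a power. In the applications $B\le K^C$, although $E^a$ oscillates at frequency $k$, so that errors of order $e^{-c\sqrt M}$ can be corrected.

We also use the following consequences of the Leibniz and Sobolev inequalities, for $h\le1$:
\begin{equation}\label{elem}
\begin{gathered}
\|uv\|_h\le\|u\|_{L^\infty,h}\|v\|_h,\\
\|\D_{t,x}u\|_{h/2}+\|\cN u\|_{h/2}+\|u\|_{L^\infty,h/2}\le Ch^{-2}\|u\|_h .
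\end{gathered}
\end{equation}
Finally, Lemma~\ref{lin} below implies
\begin{equation}\label{maxi}
\|u\|_{\cB}\le C\|u\|_{L^\infty_zH^1}+C\|(i\D_z+\Delta)u\|_{L^\infty_zH^1}.
\end{equation}

\subsection{Construction of the correctors}

\begin{prop}\label{step}
Let $0\le z_0\le\mez$. Let $E$ be a solution of $\cP(E)=0$ on $[0,z_0]$, of size $K$, whose trace $\Phi$ at $z_0$ is a pump with parameters $(\Lambda,R,\ell)$, with $\Lambda$ large enough. Let $z_0'=z_0+\zeta_1/k$. There is a solution $E'$ on $[0,z_0']$, of size $K'$, whose trace at $z_0'$ is the pump $\Phi'$ of Proposition~\ref{wkb}, and such that
\begin{equation}\label{close}
\|E'-E\|_{k^{-4}}\le e^{-\Gamma/3}\qquad\text{on }[0,z_0].
\end{equation}
\end{prop}

\begin{proof}
{\bf a)} Translate $E^a$ to $J=[z_0,z_0']$. We have $|J|\le2R/k$, and $E^a$ is supported in $|x|\le6R$. Hence \eqref{hypB} holds with $h=k^{-2}$ and $B=K^C$. Proposition~\ref{stab}, with $z_*=z_0'$ and $e_0=0$, gives a solution $E'$ on $J$. Its trace at $z_0'$ is $\Phi'$, and
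\begin{equation}\label{trace}
E'_{|z=z_0}=\Phi+e^{ik(x_1+t)}w+e_1,\qquad\|e_1\|_{k^{-3}}\le e^{-\sqrt M/2}.
\end{equation}
If $z_0=0$ the proof is complete.

{\bf b)} Apply Proposition~\ref{stab} on $[0,z_0]$ with $E^a=0$, $B=1$, $h=cM/k$, $z_*=z_0$ and $e_0=w$. We obtain a solution $\tilde w$ with $\|\tilde w\|_{h/2}\le Ce^{-\Gamma/2}$. In particular it has size $Ck/M$. The operator $\cN$ acts at fixed $z$ and commutes with translations in $x$. Therefore
\[
E^\flat=e^{ik(x_1+t)+ik^2(z_0-z)}\,\tilde w\big(t,z,x_1+2k(z_0-z),x_2\big)
\]
is also a solution, and $\|E^\flat\|_{c/k}\le Ce^{-\Gamma/2}$.

{\bf c)} The solutions $E$ and $E^\flat$ are almost disjointly supported. Let $\xi=x_1+R+k(z_0-z)$, and apply Lemma~\ref{tail} ii) with $V=k$ to $E$ and to $\tilde w$. It shows that the $L^2$ norms of $E$ on $\{\xi\le-1\}$ and of $E^\flat$ on $\{\xi\ge-14\}$ are at most $e^{-c\sqrt M}$. Using Gevrey cut-offs in $\xi$ and Lemma~\ref{tail} i), we write
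\[
E=u+u',\qquad E^\flat=u_\flat+u_\flat',\qquad
\|u'\|_{k^{-2}}+\|u_\flat'\|_{k^{-2}}\le e^{-c\sqrt M},
\]
where $u$ is supported in $\xi\ge-2$ and $u_\flat$ in $\xi\le-13$. The wave equation has speed one and $t\le1$. Hence
\[
u\,\overline{u_\flat}=0,\qquad u\,\cN|u_\flat|^2=0,\qquad u_\flat\,\cN|u|^2=0 .
\]
Now
\[
-\cP(E+E^\flat)=(E+E^\flat)\,\cN\big(2\re\overline EE^\flat\big)+E\,\cN|E^\flat|^2+E^\flat\cN|E|^2 ,
\]
and after expansion each nonzero term contains $u'$ or $u_\flat'$. By \eqref{elem}, $\|\cP(E+E^\flat)\|_{k^{-3}}\le e^{-c\sqrt M}$.

{\bf d)} By \eqref{elem}, \eqref{maxi} and the equations for $E$ and $E^\flat$, the sum $E+E^\flat$ satisfies \eqref{hypB} on $[0,z_0]$ with $h=k^{-3}$ and $B=K^C$. Indeed the terms which involve only $E$ are bounded by $K^C$, and the others by $k^Ce^{-\Gamma/2}$. Proposition~\ref{stab}, with $z_*=z_0$ and the data $e_1$, gives a solution
\[
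E'=E+E^\flat+e,\qquad\|e\|_{k^{-4}}\le e^{-c\sqrt M},
\]
on $[0,z_0]$, whose trace at $z_0$ is \eqref{trace}. The two pieces form a solution on $[0,z_0']$. It satisfies \eqref{close}, and it has size $k^4\le K'$.
\end{proof}

\subsection{Choice of the first pump, proof of Theorem~\ref{main}}

{\bf a)} After a regularization, we may assume that $\Psi$ is of Gevrey class $2$, has compact support, and vanishes for $t\le t_0$, where $0<t_0\le T/2$. Fix $m$ with $m(\mez-s)>\mez$. For $L$ large, let $\kappa=L^{-3/4}$, $t_1=1-\kappa(T-t_0)$ and
\[
\Phi_0=\frac1\kappa\Psi\Big(T+\frac{t-1}\kappa,\frac x\kappa\Big)
+L^{1/2}\chi\Big(\frac{2(t-1)}{\kappa T}\Big)\chi(x_1+t-1)\,\chi(L^mx_2).
\]
The line density of the first term is $O(\kappa^{-1})$. So the line density $\Lambda_0$ of $\Phi_0$ is comparable to $L$, and $\tau_0=O(L^{-0.97})=o(\kappa)$. For $t\ge1-\tau_0$ the second term is annihilated by $\D_t-\D_{x_1}$. Hence
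\[
\int\Theta^2dy=O(\tau_0^2\kappa^{-3})=O(L^{0.31}),
\]
which is smaller than $\Gamma_0^{-20}\Lambda_0=\Lambda_0^{0.8}$. The size of $\Phi_0$ is bounded by a power of $L$, hence by $K_0$. Thus $\Phi_0$ is a pump with parameters $(\Lambda_0,10,10)$.

{\bf b)} Start with $z_0=0$ and $E^{(0)}=\Phi_0$, and apply Proposition~\ref{step} repeatedly. We obtain solutions $E^{(j)}$ on $[0,z_j]$, of size $K_j$, whose traces $\Phi_j$ at $z_j$ are pumps with parameters $(\Lambda_j,R_j,\ell_j)$. Here $R_j=10\cdot6^j$, the sequence $\ell_j$ converges, and $\Gamma_{j+1}\ge\mez\Gamma_j^{3/2}$. The induction can be continued indefinitely, because for large $L$
\[
z_j\nearrow Z_*\le\sum_j2\Gamma_j/k_j\le k_0^{-1/2}\le\tfrac12 .
\]

By \eqref{close}, $E^{(j)}$ converges in $L^2_x$ with all its derivatives in $(t,x)$, uniformly for $z$ in compact subsets of $[0,Z_*[$. The limit $E$ solves $\cP(E)=0$, and
\begin{equation}\label{limit}
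\|(E-E^{(j)})(t,z)\|_{H^2}\le e^{-\Gamma_j/4}\qquad(z\le z_j).
\end{equation}

The convergence takes place in $\cS$. Indeed, since $\Phi_j$ is supported in $|x|\le R_j$, the two parts of Lemma~\ref{tail} show that
\[
\|(1+|x|)^p\D^\alpha_{t,x}E^{(j)}\|_{L^2}\le K_j^{C(p,\alpha)} .
\]
By the Cauchy--Schwarz inequality and \eqref{close}, the same norm of $E^{(j+1)}-E^{(j)}$ is at most $e^{-\Gamma_j/6}K_{j+1}^{C'(p,\alpha)}$. This is summable by \eqref{next}. The equation then shows that $E$ and $n=\cN|E|^2$ are smooth in $z$ too, with values in $\cS$.

By \eqref{limit} and \eqref{lower}, for $0<\sigma\le1$,
\[
|E(1,z_{j+1},\ell_{j+1}-4\tau_j,0)|\ge\Lambda_j^{3/4}-1,\qquad
\|E(1,z_{j+1})\|_{H^\sigma}\ge k_j^\sigma M_j^{-C}-1 .
\]
Both lower bounds tend to infinity, and $\ell_{j+1}-4\tau_j$ converges.

{\bf c)} We return to the original scale. The functions
\[
\kappa E\big(1+\kappa(t-T),\kappa^2z,\kappa x\big),\qquad
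\kappa^2n\big(1+\kappa(t-T),\kappa^2z,\kappa x\big)
\]
solve \eqref{sys} for $t\le T$ and $z<Z=\kappa^{-2}Z_*$. They vanish for $t\le t_0$ and satisfy \eqref{blow}. This change of scale does not increase the $H^s$ norm. By \eqref{limit} with $j=0$, the left hand side of \eqref{small} is
\[
O\big(\kappa L^{1/2}+L^{\mez-m(\mez-s)}+e^{-\Gamma_0/4}\big).
\]
This quantity and $Z\le L^{3/2}k_0^{-1/2}$ tend to $0$ as $L\to\infty$. Theorem~\ref{main} is proved.

\section{Proofs}

\subsection{Lemmas}

\begin{proof}[Proof of Lemma~\ref{maj}]
Write $h=h_j$. The product estimates follow from $|uv|_p\le\sum_i\binom pi|u|_i|v|_{p-i}$. The operator $\Box^{-1}$ commutes with $\D$ and has a positive kernel of mass at most one. As $h$ is independent of $x$ and nonincreasing in $t$, this gives $[\Box^{-1}f]\le\sup[f]$. Three derivatives cost at most $h^{-3}\sup_p(p+3)^6(1-\frac1{4M})^p\le M^C$. This proves i).

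The field $Y$ commutes with the three integrations, so it is enough to prove ii) and iii) for $[\,\cdot\,]$. In ii), the derivatives which contain $\D_\zeta$ contribute at most $h[f]$. The others pass under the integral, and $h$ is nonincreasing in $\zeta$.

For iii), let $V=X$ or $Y$ and $u=V^{-1}f$. We truncate the series defining $[u]$ at an arbitrary order; the estimates do not depend on this order. The components of $\omega$ satisfy $|\omega|_i\le i!\,(C/r)^i$. Along the integral curves of $V$ in $\Sigma$ we have, almost everywhere,
\[
V|u|_p\le|f|_p+4\sum_{i=1}^p\binom pi|\omega|_i|u|_{p-i+1}.
\]
With $l=p-i+1\le p$, there holds $\binom pi\,p!^{-2}\le l\,i!^{-1}\,l!^{-2}$. Since $h/r$ is small, it follows that
\[
V[u]\le[f]+\Big(\frac{Vh}h+\frac Cr\Big)\sum_ll\,\frac{h^l}{l!^2}|u|_l .
\]
On $\Sigma$, both $Xh/h=-2C_1/\varrho$ and $Yh/h=-C_1/\tau$ are at most $-C_1/r$. For $C_1\ge C$ we get $V[u]\le[f]$.

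It remains to bound the initial values. If $V=Y$, all the derivatives of $u$ vanish at $t=1-\tau$. If $V=X$, the tangential derivatives vanish at $\zeta=0$, and
\[
\tfrac1{20}\D_\zeta u=\tfrac1{20}f+\tfrac1{10}\,\omega\cdot\nabla u .
\]
Hence $[u]\le h[f]+\frac15[\omega][u]$ at $\zeta=0$. As $[\omega]\le2$, this gives $[u]\le[f]$ there.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tail}]
i) By Plancherel's theorem, $\|\D_x^\beta u\|_{L^2}^2\le\eps\|\D_x^{2\beta}u\|_{L^2}$. In time we use the Landau--Kolmogorov inequality on a half line,
\[
\sup\|f^{(p)}\|\le C^p\big(\sup\|f\|\big)^{1/2}\big(\sup\|f^{(2p)}\|\big)^{1/2}
\]
(see \cite{Go}), with $f=\D_x^\beta u$. We obtain $\|\D^\alpha_{t,x}u\|_{L^2}\le\eps^{1/4}K_1(CK_1)^{|\alpha|}|\alpha|!^2$.

ii) Let $\phi$ be a real Gevrey function supported in $[0,1]$ with $\int\phi^2=1$, and let $H$ be the primitive of $\phi^2$ which vanishes at $0$. Evaluate both at $x_1-V|z-z_0|$. The potential $\cN|u|^2$ is real. Hence for $z>z_0$, with the unitary Fourier transform,
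\[
\frac d{dz}\int H|u|^2dx=\int(2\xi_1-V)\,|\widehat{\phi u}|^2d\xi
\le2\int_{|\xi_1|\ge V/2}|\xi_1|\,|\widehat{\phi u}|^2d\xi .
\]
We have $\|\D_{x_1}^p(\phi u)\|_{L^2}\le(CK_1)^{p+1}p!^2$. Optimizing in $p$, we bound the right hand side by $CK_1^3e^{-c\sqrt{V/K_1}}$. The integral of $H|u|^2$ vanishes at $z_0$, and the estimate follows. The case $z<z_0$ is the same.
\end{proof}

\subsection{Linear and bilinear estimates}

Here $t$ is a parameter, and $z$ varies in an interval $I$ of length at most one, with an endpoint $z_*$. Let
\[
\cI f=-i\int_{z_*}^ze^{i(z-z')\Delta}f(z')\,dz' .
\]
Let $u=\sum u_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley decomposition in $x$. Set $\cA=L_1^{\infty,2}+L_2^{\infty,2}$ and $\cA'=L_1^{1,2}\cap L_2^{1,2}$. By H\"older's inequality,
\begin{equation}\label{hold}
\|uv\|_{L^2}\le\|u\|_{\cA}\|v\|_{\cB},\qquad\|uv\|_{\cA'}\le\|u\|_{L^2}\|v\|_{\cB}.
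\end{equation}
Define
\begin{align*}
\|u\|_{\XX_\lambda}&=\|u\|_{L^\infty_zL^2}+\|u\|_{L^4}+\lambda^{1/2}\|u\|_{\cA}
+\frac{\|u\|_{\cB}}{\lambda^{1/2}\ln(2\lambda)},\\
\|f\|_{\YY_\lambda}&=\inf_{f=f_1+f_2+f_3}\ \|f_1\|_{L^1_zL^2}+\|f_2\|_{L^{4/3}}+\lambda^{-1/2}\|f_3\|_{\cA'} .
\end{align*}
The space $\XX^s$ consists of the $u\in C^0(I;H^s)$ for which $\|u\|_{\XX^s}^2=\sum\lambda^{2s}\|u_\lambda\|_{\XX_\lambda}^2$ is finite. The norm of $\YY^s$ is defined in the same way. Note that $L^1_zH^s\subset\YY^s$, and that $\XX^s\subset\cB$ for $s>\mez$. In this subsection and in Section~5 the constants may depend on $s$.

\begin{lem}[{\cite[Lemmas 2.1 and 2.2]{HKKS}}]\label{lin}
Uniformly in $\lambda$ and $I$,
\[
\|e^{i(z-z_*)\Delta}u_\lambda\|_{\XX_\lambda}\le C\|u_\lambda\|_{L^2},\qquad
\|\cI f_\lambda\|_{\XX_\lambda}\le C\|f_\lambda\|_{\YY_\lambda}.
\]
\end{lem}

These are the Strichartz, local smoothing and maximal function estimates, which go back to \cite{KPV,BIKT}. The term $f_1$ is not included in \cite{HKKS}; it is handled by the first estimate and Minkowski's inequality. For $\lambda=1$, the norms $\cA$ and $\cA'$ are compared with $L^\infty_zL^2$ and $L^1_zL^2$ by Bernstein's inequality.

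For the wave equation we only use the energy estimate
\begin{equation}\label{wave}
\|\cN\rho(t)\|_{L^2_zH^{\sigma-1}}\le\int_0^t\|\rho(t')\|_{L^2_zH^\sigma}\,dt' .
\end{equation}

\begin{lem}\label{bil}
For $s>\mez$,
\begin{equation}\label{B}
\|u\bar v\|_{L^2_zH^{s+1/2}}\le C\|u\|_{\XX^s}\|v\|_{\XX^s},\qquad
\|nu\|_{\YY^s}\le C\|n\|_{L^2_zH^{s-1/2}}\|u\|_{\XX^s}.
\end{equation}
If $\|E\|_{\cB\cap L^\infty}+|I|\,\|\nabla E\|_{L^\infty}\le B$, then
\begin{equation}\label{M}
\|\overline Eu\|_{L^2_zH^{1/2}}\le CB\|u\|_{\XX^0},\qquad
\|nE\|_{\YY^0}\le CB\|n\|_{L^2_zH^{-1/2}} .
\end{equation}
\end{lem}

\begin{proof}
Write $u\bar v=\sum u_\lambda\bar v_{\le\lambda}+\sum u_{<\lambda}\bar v_\lambda$. Each term has frequencies $O(\lambda)$. By \eqref{hold},
\[
\|u_\lambda\bar v_{\le\lambda}\|_{L^2}\le C\lambda^{-1/2}\|u_\lambda\|_{\XX_\lambda}\|v\|_{\cB},
\]
and the second sum is symmetric. This gives the first estimate.

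Next write $nu=\sum n_\lambda u_{\le\lambda/8}+\sum n_{<8\lambda}u_\lambda$. The terms of the first sum have frequencies comparable to $\lambda$, and their norm in $\cA'$ is at most $C\|n_\lambda\|_{L^2}\|u\|_{\cB}$. Those of the second have frequencies $O(\lambda)$, and their norm in $L^{4/3}$ is at most $C\|n\|_{L^2}\|u_\lambda\|_{L^4}$. This proves \eqref{B}.

For \eqref{M}, the sums $\sum u_\lambda\overline E_{\le\lambda/8}$ and $\sum n_\lambda E_{\le\lambda/8}$ are estimated by \eqref{hold} and almost orthogonality. The other terms satisfy
\begin{align*}
\|\overline E_\lambda u_{<8\lambda}\|_{L^2_zH^{1/2}}&\le C\lambda^{1/2}\|E_\lambda\|_{L^2_zL^\infty}\|u\|_{L^\infty_zL^2},\\
\|E_\lambda n_{<8\lambda}\|_{L^1_zL^2}&\le C\lambda^{1/2}\|E_\lambda\|_{L^2_zL^\infty}\|n\|_{L^2_zH^{-1/2}} .
\end{align*}
They can be summed, since $\lambda^{1/2}\|E_\lambda\|_{L^2_zL^\infty}\le CB\min\big((\lambda|I|)^{1/2},(\lambda|I|)^{-1/2}\big)$.
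\end{proof}

\subsection{Proof of Proposition~\ref{stab}}

With $n^a=\cN|E^a|^2$, the equation for $e$ is
\begin{equation}\label{pert}
e=e^{i(z-z_*)\Delta}e_0+\cI\Big(-\cP(E^a)+n^ae+(E^a+e)\,\cN\big(2\re\overline{E^a}e+|e|^2\big)\Big).
\end{equation}
Divide $J$ into $\lceil C_2B\rceil$ equal intervals, where $C_2$ is a large constant, and first consider the interval $I$ which contains $z_*$. Set
\[
N_t(e)=\sum_p\frac{(h/2)^p}{p!^2}\max_{|\alpha|=p}
\Big(\|\D^\alpha_{t,x}e(t)\|_{\XX^0}+h\|\nabla\D^\alpha_{t,x}e(t)\|_{\XX^0}\Big).
\]
The operators $\cI$ and $\cN$ commute with $\D_{t,x}$, because the functions vanish for $t\le t_1$. By Leibniz' formula, multilinear estimates therefore extend to such sums. Note also that $h\|\nabla u\|_{V,h/2}\le C\|u\|_{V,h}$.

By Lemma~\ref{lin}, \eqref{hypB}, \eqref{wave} and \eqref{M},
\[
N_t\big(\cI(n^ae)\big)\le CB\frac{|I|}{|J|}N_t(e)\le\tfrac14N_t(e),
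\]
\[
N_t\big(\cI(E^a\cN(2\re\overline{E^a}e))\big)\le C_3B^2\int_0^tN_{t'}(e)\,dt' .
\]
Let $\beta=4C_3B^2$. For the norm $\sup_{0\le t\le1}e^{-\beta t}N_t(e)$, the linear part of \eqref{pert} has norm at most $\mez$.

The norm of $\XX^1$ is equivalent to $\|u\|_{\XX^0}+\|\nabla u\|_{\XX^0}$. Hence \eqref{B} with $s=1$ and \eqref{M} show that the other terms come from bilinear and trilinear maps of norm at most $CBh^{-3}e^{3\beta}$. Let $\eps'$ be the sum of $\|\cP(E^a)\|_h$ and of the norm of $e_0$ obtained from $\sup_tN_t$ by replacing $\XX^0$ with $L^2$. If $\eps'\le h^3e^{-CB^2}$, the contraction principle gives a solution on $I$ with $\sup_tN_t(e)\le Ce^\beta\eps'$.

This bound controls the trace of $e$ at the other end of $I$ in the same norm as $e_0$, with no further loss in $h$. We can therefore repeat the argument on the successive intervals. The total factor is at most $(Ce^\beta)^{C_2B+1}\le e^{CB^3}$, and the hypothesis on $\eps$ ensures the required smallness at each step. \qed

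\section{Sobolev solutions of the Goursat problem}

\subsection{Proof of Theorem~\ref{wp}}

Take $I=[0,Z]$ with $Z\le1$, and $z_*=0$. By Lemma~\ref{lin}, \eqref{wave} and \eqref{B},
\begin{equation}\label{tri}
\big\|\cI\big(u_1\cN(u_2\overline{u_3})\big)(t)\big\|_{\XX^s}
\le C\|u_1(t)\|_{\XX^s}\int_0^t\|u_2\|_{\XX^s}\|u_3\|_{\XX^s}\,dt' .
\end{equation}
The assertion on small data follows by Picard's iterations in $C^0([0,T];\XX^s)$.

In general, let $\mathcal V$ be the ball of radius $\eta\le1$ around the given function, and choose $E_0^\sharp\in\mathcal V\cap C^0([0,T];H^{s+3})$. Let $E^a=e^{iz\Delta}E_0^\sharp$. Then $\|E^a(t)\|_{\XX^s}\le B$, with $B$ independent of $\eta$ and $Z$, and
\[
\|n^a(t)\|_{L^2_zH^{s-1/2}}+\|\cP(E^a)(t)\|_{L^1_zH^s}\le C_\eta Z^{1/2}.
\]
We solve \eqref{pert} with $e_0=E_0-E_0^\sharp$, using the norm $\sup_te^{-\beta t}\|e(t)\|_{\XX^s}$ with $\beta=CB^2$. By \eqref{B} and \eqref{tri}, the linear part has norm at most $\mez$ when $C_\eta Z^{1/2}$ is small. The bounds for the nonlinear terms depend only on $B$ and $T$. Choosing first $\eta$ and then $Z$ small, we obtain a contraction, uniformly for $E_0\in\mathcal V$. This gives existence and Lipschitz dependence.

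Let $(E,n)$ and $(\tilde E,\tilde n)$ be two solutions with the same data, with $E$ and $\tilde E$ in $C^0([0,T];\XX^s)$. Then $e=\tilde E-E$ and $\nu=\tilde n-n$ satisfy
\begin{equation}\label{diff}
e=\cI(ne+\nu\tilde E),\qquad\nu=\cN\re\big((\overline E+\overline{\tilde E})e\big).
\end{equation}
Since $n\in C^0([0,T];L^2_zH^{s-1/2})$, we can divide $I$ into finitely many intervals on which the norm of $n(t)$ is small, uniformly in $t$. On each of them in turn, \eqref{B}, \eqref{tri} and Gronwall's lemma give $e=0$. \qed

\medbreak
By Duhamel's formula, smooth solutions with values in $\cS$ belong to the uniqueness class. So the solution of Theorem~\ref{main} is the one given by Theorem~\ref{wp}, and $Z$ is its maximal distance of existence.

\subsection{Proof of Corollary~\ref{cor}}

Suppose that all the data in the statement have global smooth solutions. In the variables of \eqref{sys}, this concerns the problem where $(E,n,\D_tn)$ is prescribed on a line $t+z={\rm const}$. Let $(E,n)$ be given by Theorem~\ref{main} with $\Psi=0$ and $\delta/2$ in place of $\delta$, and extend it by $0$ for $t<0$. Then $\|E(t,z)\|_{L^2}\le\delta/2$ everywhere.

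Assume that $(E,n)$ is smooth up to $z=Z$, with values in $H^\infty$, for $t\le T'$. This is true for $T'=0$. Let $T''=\min(T,T'+Z/2)$. The trace of $(E,n,\D_tn)$ on the closed segment $\{t+z=T'',\ 0\le z\le Z\}$ is smooth. Extend it to the whole line, with compact support in $z$ and with $\|E\|_{L^2_x}\le\delta$. Let $(\tilde E,\tilde n)$ be the corresponding solution on $\Omega=\{t+z\ge T''\}$.

For $t\le T''$ and $0\le z\le Z'<Z$, the functions $e=1_\Omega(\tilde E-E)$ and $\nu=1_\Omega(\tilde n-n)$ satisfy \eqref{diff}, with $1_\Omega\tilde E$ in place of $\tilde E$ and with the wave equation solved from $t=T''-Z$. The function $n$ is bounded there. By \eqref{maxi}, the estimates \eqref{M} apply to $E(t)$ and $1_\Omega\tilde E(t)$, uniformly in $t$. Gronwall's lemma in $\XX^0$, on short intervals of $z$, gives $e=0$ and $\nu=0$.

Therefore $(E,n)$ is smooth up to $z=Z$ for $t\le T''$. After finitely many steps $T''=T$, which contradicts \eqref{blow}. \qed

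\section{Remarks and comments}

\subsection{The nature of the singularity}

The collapse of Theorem~\ref{main} differs from ordinary self-focusing, in which at least the critical power concentrates at a point. Here the total power is arbitrarily small, and the quantity which diverges is the line density $\Lambda_j$. The time dependence of the density is essential: each pump moves at the speed of sound, and stays in contact with the acoustic wave that it drives.

By Theorem~\ref{wp}, the data cannot be small in $H^s$, $s>\mez$, when $T$ is fixed and $Z\le1$. They can if the pulse and the plasma are long. Indeed, the change of $E$ into $\kappa E(\kappa t,\kappa^2z,\kappa x)$ preserves the power and multiplies the $\dot H^m$ norm by $\kappa^m$. Thus, for every $m$, there are collapsing beams for which $\sup_t\|E_0(t)\|_{H^m}$ is arbitrarily small.

\subsection{Limitations and physical interpretation}

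We have not treated the case $s=\mez$, and we do not claim that the collapse is stable. Our boundary data decrease rapidly, but the construction does not give compact support, because the $j$-th wave enters the plasma at a distance of order $k_jz_j$ from the origin.

The frequencies $k_j$ eventually leave the range where the paraxial approximation is justified, and \eqref{sys} contains no damping of the ion waves. Theorem~\ref{main} is therefore a statement about the model. Together with Theorem~\ref{wp}, it shows what becomes of the instability of \cite{Me} for finite beams. Localization restores well-posedness for $s>\mez$, but the amplification can still produce a singularity, and no bound on the power and on the intensity of the incoming beam excludes it.

\end{document}
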